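\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\mathbb{P}^1}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\uu}{\mathcal{U}}
\newcommand{\yy}{\mathcal{Y}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gal}{\Gal(\overline{\q}/\q)}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{coro}[lem]{Corollary}

\title[Unramified alternating extensions]{Unramified alternating extensions of a fixed number field and $M_{11}$-covers of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is a number field which has everywhere unramified Galois extensions with group~$A_m$ for infinitely many~$m$. This answers a question of Leshin. We also obtain number fields of unbounded degree~$m$ and bounded root discriminant whose Galois group over~$\q$ is~$A_m$ or~$S_m$.

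The fields come from the Galois action on covers, with group~$M_{11}$, of the curves in an infinite tower. The tower is built so that the $p$-adic behaviour of these covers does not deteriorate as the genus grows. This bounds the wild ramification, and it lets a single specialization keep all the monodromy groups intact.
\end{abstract}

\maketitle

\section{Introduction}

Take a number field~$K$, and write~$K^{ur}$ for the union of its finite extensions which are unramified at every place. The group~$\Gal(K^{ur}/K)$ may be infinite, as Golod and Shafarevich showed by exhibiting a large pro-$p$ quotient. We are interested in quotients at the opposite extreme:

\begin{quote}
Can one and the same number field have unramified Galois extensions with group~$A_m$ for infinitely many~$m$?
\end{quote}

The question is raised by Leshin in~\cite{leshin}, and we shall prove that the answer is yes. Some background will show where the difficulty lies.

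If the base field may depend on~$m$, then quadratic fields are enough, by results of Uchida and Yamamoto \cite{uchida, yamamoto} refined by Kedlaya~\cite{kedlaya}. For a fixed base field, the root discriminant $|\mathrm{disc}\, L|^{1/[L:\q]}$ is constant among the unramified extensions~$L$. Call a number field of degree~$m$ {\em full} if its Galois closure has group~$A_m$ or~$S_m$. It is then natural to look for infinitely many full fields with bounded root discriminant. The published infinite families with bounded root discriminant that we know of, such as those in \cite{maire, hmr}, lie in a solvable extension of a fixed number field. They contain only finitely many full fields.

A weaker demand, considered by Malle and Roberts~\cite{mr}, is that the ramified primes stay in a fixed finite set. Roberts and Venkatesh~\cite{rv} conjecture that it can be met, although the usual mass heuristic predicts the contrary. They show that many Hurwitz spaces have alternating or symmetric monodromy, and they leave open the problem of specializing: the rational points supplied by Hilbert's theorem depend on the cover, and bring in new primes. For Leshin's question we must solve this problem, and we must also bound the wild ramification independently of the degree.

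\[ \star \star \star \]

Our starting point is an idea from Guillot's paper~\cite{guillot}. There~$\gal$ acts on {\em $G$-dessins}, which are covers with three branch points equipped with an action of a finite group~$G$. In the regular case these are the generating pairs of~$G$ up to conjugation. When~$G$ is simple and non-abelian, a lemma of Hall~\cite{hall} says that inequivalent pairs together generate a direct power of~$G$. Guillot uses this to describe explicitly a permutation group~$\mathcal{GT}_{\!1}(G)$ through which the derived subgroup of~$\gal$ acts. For the Mathieu group~$M_{11}$ he finds alternating composition factors as large as~$A_{33}$.

Such a group bounds the Galois action from above. We shall set up a situation in which the analogous bound is attained. We keep the group~$M_{11}$, but replace the line by the curves~$C$ in an infinite tower of covers~$f \colon C \to \p$. We consider the $M_{11}$-covers of~$C$ branched over a fibre~$f^{-1}(t)$ and two further points. As~$t$ moves, Hall's lemma shows that these covers are permuted in all even ways.

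The tower is chosen so that, at each prime dividing~$|M_{11}|$, its curves are glued from a fixed finite list of pieces along long annuli. This has two effects. First, the covers can be followed as~$t$ moves in a $p$-adic disc whose radius does not depend on~$C$. It follows that one integer~$t$ preserves the monodromy groups for all the curves at once. Second, all the covers are defined over one finite extension of~$\q_p$.

To prove that the tower is infinite, we kill the Galois action on a geometric pro-$2$ fundamental group and apply the Golod--Shafarevich inequality. This device appears in recent work of Keller and Pagano~\cite{kp} and of Chenal~\cite{chenal}, on arithmetic surfaces with infinite fundamental group. We need different local conditions, and give a complete argument.

\[ \star \star \star \]

Here are the precise results.

\begin{thm} \label{thm-main}
There is a number field~$K$ which has, for infinitely many~$m$, a Galois extension with group~$A_m$ unramified at every place. The number of such extensions is unbounded as a function of~$m$.
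\end{thm}

Every finite group embeds in~$A_m$ for all large~$m$, so we draw:

\begin{coro}
Every finite group is the Galois group of an extension of number fields lying between~$K$ and~$K^{ur}$. All these fields have the same root discriminant.
\end{coro}

The extensions in Theorem~\ref{thm-main} descend to~$\q$, and what we really prove is the following.

\begin{thm} \label{thm-q}
There exist a finite set~$S$ of primes, a finite extension~$E_p/\q_p$ for each~$p \in S$, and a constant~$\varepsilon > 0$, with the following property. For infinitely many~$m$, there are at least~$\varepsilon \log m$ number fields~$L$ of degree~$m$, with distinct Galois closures~$\tilde L$, such that
\begin{enumerate}
\item $\Gal(\tilde L/\q)$ is~$A_m$ or~$S_m$,
\item $\tilde L$ is unramified at all primes outside~$S$,
\item $\tilde L E_p / E_p$ is unramified for all~$p \in S$.
\end{enumerate}
In particular, the root discriminants of these fields are bounded.
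\end{thm}

Our field~$K$ is totally complex and of very large degree. We do not obtain a real quadratic field, which Leshin mentions as a case of interest.

Section~\ref{sec-gen} collects the results which we quote. In Section~\ref{sec-hilbert} we prove an irreducibility criterion in which the degree of the cover plays no role. Section~\ref{sec-tuples} contains the group theory, Section~\ref{sec-tower} the tower, and Section~\ref{sec-hurwitz} the Hurwitz covers. We specialize and prove the theorems in Section~\ref{sec-spec}.

\section{Generalities} \label{sec-gen}

\subsection{Notation}

Throughout we put
\[ T = M_{11} \, , \qquad e = |T| = 7920 \, , \qquad W = \{ 2, 3, 5, 11 \} \, , \]
so that~$W$ is the set of primes dividing~$e$. The group~$T$ is simple, with no outer automorphisms and with trivial Schur multiplier. It has a single class~$c$ of involutions, and it contains a copy of~$S_3$; see~\cite{atlas}.

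A {\em $G$-cover} of a curve is a normal finite cover with an action of~$G$, which is a $G$-torsor outside finitely many points. It need not be connected. A cover {\em splits} over a region if its restriction is a disjoint union of copies of that region. We fix embeddings of~$\overline{\q}$ into~$\C$ and into each~$\C_p$. We normalize $|p|_p = 1/p$, and all $p$-adic radii are powers of~$p$.

\subsection{Families of curves} \label{subsec-sga}

Let~$\mathcal{S}$ be a connected scheme, smooth over~$\z$. Let $h \colon X \to \mathcal{S}$ be obtained from a smooth projective curve over~$\mathcal{S}$, with geometrically connected fibres, by deleting a divisor which is finite étale over~$\mathcal{S}$. The following is in \cite[XIII, 2.9, 4.3, 4.4]{sga}.
\begin{enumerate}
\item[(a)] If~$|G|$ is invertible on~$\mathcal{S}$, then~$R^1h_*G$ is represented by a finite étale $\mathcal{S}$-scheme, and commutes with base change. Its geometric points are the isomorphism classes of $G$-torsors over the geometric fibres of~$h$.
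\item[(b)] Suppose that~$2$ is invertible on~$\mathcal{S}$ and that~$h$ has a section. Let~$F$ be the maximal pro-$2$ quotient of the fundamental group of a geometric fibre. Then the section gives an action of~$\pi_1(\mathcal{S})$ on~$F$, and~$\pi_1(X)$ maps onto~$F \rtimes \pi_1(\mathcal{S})$.
\end{enumerate}

We use Abhyankar's lemma in the following form \cite[XIII, 5.3]{sga}. Let~$R$ be a strictly henselian regular local ring, and let~$u$ be a regular parameter such that~$R/u$ has characteristic~$0$. Then the normalization of~$R$ in a connected finite étale cover of~$\Spec R[1/u]$ is~$R[u^{1/n}]$, for some~$n$ invertible in~$R$.

\subsection{Covers of $p$-adic annuli}

Finite rigid analytic covers can be glued along a finite covering by affinoids. Finite analytic covers of a projective curve over a $p$-adic field, or over an affinoid algebra, are algebraic, and so are their morphisms~\cite{kopf}. We refer to this as GAGA. See \cite[\S 4]{harbater} for the patching method which it supports.

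Call a $T$-torsor over the circle~$|z| = r$ {\em Kummer} if it is induced from the $\mu_e$-torsor~$w^e = z$ along a homomorphism~$\mu_e \to T$. A theorem of Gabber and Lütkebohmert says that an étale cover of an annulus over~$\C_p$ is a disjoint union of covers~$w^n = z$, once both radii have been moved inwards by a factor depending only on~$p$ and the degree. See \cite[\S 2]{lut} and \cite[Theorem 2.4.3]{ramero}. We need this case:

\begin{thm} \label{thm-kummer}
For each prime~$p$ there is a constant~$\kappa = \kappa_p < 1$ such that, for any~$r$, any $T$-torsor over the annulus $\kappa r \le |z| \le \kappa^{-1} r$ over~$\C_p$ is Kummer over the circle~$|z| = r$.
\end{thm}

\subsection{Tame inertia}

Let~$p$ be odd, and let~$I_p$ be the inertia group of~$\q_p$. For~$a$ prime to~$p$, let~$I_p(a)$ be the subgroup fixing~$p^{1/a}$. Let~$\Xi \subset \p(\q_p)$ be a finite set with at least three points. Write~$\pi$ for the maximal prime-to-$p$ quotient of the geometric fundamental group of~$\p \smallsetminus \Xi$. The fundamental group of this curve over~$\q_p^{ur}$ has a quotient~$\tilde\pi$ which is an extension of~$I_p$ by~$\pi$.

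\begin{lem} \label{lem-twists}
There are a section~$s \colon I_p \to \tilde\pi$ and finitely many elements~$\gamma_i \in \pi$ with the following property. For all~$a$ prime to~$p$, the group~$s(I_p(a))$ acts trivially on the quotient of~$\pi$ by the closed normal subgroup generated by the~$\gamma_i^a$.
\end{lem}

\begin{proof}
By \cite[Theorems 1.2 and 2.4]{hy}, the outer action of~$I_p$ on~$\pi$ lifts to an action of the tame quotient, in which a generator acts as a product of Dehn twists about disjoint simple loops~$\gamma_i$. As~$\pi$ has trivial centre, $\tilde\pi$ is the pull-back of $Aut(\pi) \to Out(\pi)$, so the lift defines a section~$s$. The $a$-th power of the twist about~$\gamma_i$ only inserts conjugates of~$\gamma_i^{\pm a}$ into a based loop.
\end{proof}

\subsection{The Golod--Shafarevich inequality}

Write~$d(Q)$ and~$r(Q)$ for the minimal numbers of generators and relations of a pro-$2$ group~$Q$. The next lemma is a standard way of cutting a tower, as in~\cite{hmr}.

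\begin{lem} \label{lem-gs}
Suppose that~$d(Q) \ge 3$ and $r(Q) < d(Q)^2/4$. Given finitely many elements of~$Q$, there are a power~$k$ of~$2$ and an infinite quotient of~$Q$ in which their $k$-th powers are trivial.
\end{lem}

\begin{proof}
A pro-$2$ group with~$d$ generators, and relations of depths~$k_j$ in the Zassenhaus filtration, is infinite if $1 - d\tau + \sum \tau^{k_j} < 0$ for some~$0 < \tau < 1$; see~\cite{ershov}. For~$\tau = 2/d(Q)$ we have $1 - d(Q) \tau + r(Q) \tau^2 < 0$. Each new relation adds at most~$\tau^k$ to the left-hand side.
\end{proof}

\section{A uniform irreducibility criterion} \label{sec-hilbert}

The criterion below is an application of the simplest case of the Borel--Dwork argument~\cite{dwork}. Radii of convergence of algebraic functions were studied by Dwork and Robba~\cite{dr}, and their use for Hilbert's theorem goes back to Sprind\v{z}uk and Bombieri. The statement is close in spirit to the arithmetic Lefschetz theorems of Ihara and Bost \cite{ihara, bost}.

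Let~$B' \subset \z$ be finite and non-empty. Let~$S_0$ be a finite set of primes, containing those which divide a difference of two distinct elements of~$B'$. Put $\oo = \z[1/S_0]$ and $\uu = \mathbb{A}^1_\oo \smallsetminus B'$.

\begin{prop} \label{prop-hilbert}
Let~$t \in \z \smallsetminus B'$, and let~$r_p > 0$ for~$p \in S_0$. Assume that
\begin{enumerate}
\item no~$t - b$ with~$b \in B'$ is divisible by the square of a prime outside~$S_0$,
\item $\min_{b \in B'} |t - b| \cdot \prod_{p \in S_0} r_p > 1$.
\end{enumerate}
Let~$\yy \to \uu$ be a finite étale cover which splits over each disc $|x - t|_p \le r_p$ over~$\C_p$, these discs being disjoint from~$B'$. Then~$\gal$ and~$\pi_1(\uu)$ induce the same group of permutations of the fibre over~$t$.
\end{prop}

\begin{proof}
The hypothesis on~$\yy$ passes to fibre products and to components. So we may assume that~$\yy$ is connected and Galois, and we must show that the algebra~$\mathcal{A}$ of the fibre over~$t$ is a field. Suppose that it has an idempotent~$\epsilon \ne 0, 1$.

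Put~$z = x - t$, and let~$\mathcal{R}$ be the integral closure of~$\oo[z]$ in~$\q(\yy)$. As the cover is étale at~$t$, we have $\mathcal{R} \otimes_{\oo[z]} \q[[z]] = \mathcal{A}[[z]]$. For~$y \in \mathcal{R}$, consider
\[ \operatorname{Tr}(\epsilon y) = \sum_i a_i z^i \in \q[[z]] \, . \]
This is the sum of the branches of~$y$ at those points of the fibre where~$\epsilon = 1$. We claim that it is a polynomial.

Let~$q \notin S_0$ be a prime. Put~$R = \z_q[[z]]$ and $\mathcal{R}_q = \mathcal{R} \otimes_{\oo[z]} R$, which is normal by excellence. We check that~$\mathcal{R}_q / z$ is normal too. If~$q$ divides no~$t - b$, this ring is étale over~$\z_q$. Otherwise~$q$ divides~$t - b$ for just one~$b$, and just once, so that~$z$ and~$x - b$ are regular parameters of~$R$. By Abhyankar's lemma, $\mathcal{R}_q$ becomes a product of rings $R^{sh}[(x-b)^{1/n}]$ after strict henselization. Modulo~$z$ these are the discrete valuation rings $\z_q^{sh}[(t-b)^{1/n}]$, as required.

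It follows that~$\epsilon$ belongs to~$\mathcal{R}_q / z$, so it lifts to an idempotent of~$\mathcal{R}_q$. Such lifts are unique, and therefore $\operatorname{Tr}(\epsilon y) \in R$. We have shown that~$a_i \in \oo$ for all~$i$.

Now pick $r_\infty < \min |t - b|$ with $r_\infty \prod r_p > 1$. At each place $v \in S_0 \cup \{ \infty \}$, the branches of~$y$ converge on the closed disc of radius~$r_v$. So $|a_i|_v = O(r_v^{-i})$, and the product of the~$|a_i|_v$ over these places tends to~$0$. For a non-zero element of~$\oo$ this product is at least~$1$. Hence~$a_i = 0$ for large~$i$, proving the claim.

Apply this to all the powers of an element~$y \in \mathcal{R}$ generating~$\q(\yy)$ over~$\q(z)$. The power sums of a proper, non-empty subset of the conjugates of~$y$ then lie in~$\q[z]$. So the minimal polynomial of~$y$ is reducible over~$\q(z)$, which is absurd.
\end{proof}

To treat infinitely many covers with one~$t$, we need radii~$r_p$ which suit all of them. This is a strong requirement. For example, the cover~$y^{2^j} = x$ splits around a $2$-adic unit only on a disc of radius about~$2^{-j}$.

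\section{Generating tuples in~$M_{11}$} \label{sec-tuples}

Let~$\Sigma$ be a closed oriented surface of genus~$g$, and let~$D \subset \Sigma$ have~$n$ points. Writing $[a, b] = aba^{-1}b^{-1}$, we have
\[ \pi_1(\Sigma \smallsetminus D) = \langle u_1, \ldots, u_n, a_1, b_1, \ldots, a_g, b_g ~|~ u_1 \cdots u_n [a_1, b_1] \cdots [a_g, b_g] \rangle \, . \]
Let~$\Omega(\Sigma, D)$ be the set of surjections from this group to~$T$ taking each~$u_i$ into~$c$, up to conjugation. Let~$m$ be its cardinality. The group~$\mm$ of orientation-preserving mapping classes of~$(\Sigma, D)$ acts on it.

\begin{prop} \label{prop-full}
We have $m \le e^{2g+n}$, and~$m$ tends to infinity with~$n$, uniformly in~$g$. Moreover the following hold for all large~$n$ and all~$g$.
\begin{enumerate}
\item The image of~$\mm$ in~$S_m$ contains~$A_m$.
\item Let~$\sigma_1, \sigma_2$ be the standard braid generators in a disc containing just three points of~$D$. Then~$\sigma_1^2$ and~$\sigma_2^2$ induce permutations of~$\Omega(\Sigma, D)$ which do not commute.
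\end{enumerate}
\end{prop}

Results like (1) are due to Dunfield and Thurston \cite[Theorem 7.4]{dt} for~$n = 0$ and large~$g$, and to Roberts and Venkatesh~\cite{rv} for~$g = 0$. We follow their method. It relies on the Conway--Parker theorem, in the form given by Ellenberg, Venkatesh and Westerland; see \cite[Theorems 2.5 and 3.1]{wood}.

\begin{thm} \label{thm-cp}
Let~$H$ be a finite perfect group with trivial Schur multiplier, generated by a conjugacy class~$\mathbf{c}$. For all large~$n$ and all~$w \in H$, the $n$-tuples of elements of~$\mathbf{c}$ which generate~$H$ and have product~$w$ form a single, non-empty orbit of the braid group.
\end{thm}

This applies to~$(T, c)$, and also to $H = T^6$ with~$\mathbf{c} = c^6$.

\begin{lem} \label{lem-transitive}
For large~$n$ and all~$g$, the group~$\mm$ is transitive on the conjugacy classes of surjections $\phi \colon \pi_1(\Sigma \smallsetminus D) \to T^6$ taking each~$u_i$ into~$\mathbf{c}$.
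\end{lem}

\begin{proof}
An automorphism which permutes the conjugacy classes of the~$u_i$ is induced by an element of~$\mm$, up to conjugation \cite[Theorem 8.8]{fm}. We bring~$\phi$ to a normal form using such automorphisms.

First we arrange that the~$\phi(u_i)$ generate~$T^6$. If~$n > 2 |\mathbf{c}|^2$, some value occurs at least~$2|\mathbf{c}| + 1$ times among them, and a braid moves these occurrences to the front. We now have~$|\mathbf{c}|$ consecutive pairs of equal involutions, followed by one more copy. Enclose the two points of a pair in a disc, and drag it along a loop avoiding the other points. The boundary of the disc is killed by~$\phi$. So the pair is conjugated by the image of the loop, and the values on the other generators do not change. Those values generate~$T^6$, thanks to the spare copy. We can therefore make the pairs run through~$\mathbf{c}$.

Next we deal with the handles. Let~$v \in \mathbf{c}$. By Theorem~\ref{thm-cp}, applied to both~$n-1$ and~$n$, a braid arranges that~$\phi(u_n) = v$ and that $\phi(u_1), \ldots, \phi(u_{n-1})$ generate. Put $\partial = u_n [a_1, b_1]$, and consider the substitution
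\[ u_n \mapsto \partial b_1 u_n b_1^{-1} \partial^{-1} \, , \qquad a_1 \mapsto u_n a_1 \, , \]
fixing the other generators. It fixes~$\partial$, because $[u_n a_1, b_1] = \partial b_1 u_n^{-1} b_1^{-1}$, and it defines an automorphism. It replaces~$\phi(a_1)$ by~$v \phi(a_1)$, and the~$\phi(u_i)$ still generate. Repeating this, we reach~$\phi(a_1) = 1$.

The substitution $(a_1, b_1) \mapsto (a_1 b_1 a_1^{-1}, a_1^{-1})$ preserves the commutator, and turns the values~$(1, \phi(b_1))$ into~$(\phi(b_1), 1)$. Applying the previous step again, we reach $\phi(a_1) = \phi(b_1) = 1$. Now move the first handle to the last position, conjugating the others by~$[a_1, b_1]$. This only shifts the values of~$\phi$ on the handles. After~$g$ rounds, $\phi$ is trivial on all of them, and Theorem~\ref{thm-cp} with~$w = 1$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-full}]
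The upper bound is clear. By Theorem~\ref{thm-cp}, we may prescribe all but a bounded number of the values~$\phi(u_i) \in c$, while requiring that the remaining ones generate~$T$ and that~$\phi$ kill the handles. In particular~$m \to \infty$.

Six distinct elements of~$\Omega(\Sigma, D)$ have distinct kernels, since~$Out(T) = 1$. By Hall's lemma they combine into a surjection onto~$T^6$. So~$\mm$ is $6$-transitive by Lemma~\ref{lem-transitive}. A finite $6$-transitive group contains the alternating group, by the classification of finite simple groups \cite[Chapter 4]{cameron}. This gives (1).

For (2), number the points so that the disc contains the first three. Let~$a, b$ be distinct involutions of~$S_3 \subset T$. Choose~$\phi$ whose values begin with~$(a, a, b)$, and such that $\phi(u_4), \ldots, \phi(u_n)$ generate~$T$. As~$T$ has trivial centre, it is enough to compare the effects of the braids on this triple. Now~$\sigma_i^2$ conjugates the entries~$i$ and~$i+1$ by their product. So~$\sigma_1^2$ fixes~$(a, a, b)$, while~$\sigma_2^2$ takes it to a triple~$(a, a', b')$ with~$a' \ne a$, which~$\sigma_1^2$ does not fix.
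\end{proof}

\section{A tower of curves} \label{sec-tower}

\subsection{The branch points}

For~$p \in W$, put $\rho = \rho_p = \kappa_p |p|_p^4$. Choose a positive integer~$M$ such that
\[ |M|_p < |4|_p \, \kappa_p \rho_p \quad \textnormal{for all } p \in W \, . \]
Note that~$M > 10$. Let~$\nu$ be a large integer, to be fixed shortly, and define
\[ B_i = \{ i + Mj : 0 \le j < \nu \} \quad (1 \le i \le 9) \, , \qquad B = B_1 \cup \cdots \cup B_9 \, . \]
Let~$S_0$ be the set of primes up to~$M\nu$, and~$\oo = \z[1/S_0]$. The points of $B \cup \{ 0, \infty \}$ give disjoint sections of~$\p_\oo$. By Chebyshev's bound we have~$|S_0| = o(\nu)$, so there are far fewer bad primes than branch points.

For~$p \in W$ we cover~$\p_{\q_p}$ by the affinoids
\[ \Delta_i = \{ |x - i| \le \kappa^{-1} \rho \} \quad (1 \le i \le 9) \, , \qquad V = \{ |x - i| \ge \kappa \rho ~\textnormal{for all}~ i \} \, . \]
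The discs~$\Delta_i$ have radius $|p|^4 < 1/10$. So they are disjoint, and contain neither~$0$ nor~$-1$.

Let~$Z_i \to \p_\q$ be the cover obtained by extracting the square roots of the functions $(x - b)/(x - i)$, for $b \in B_i \smallsetminus \{ i \}$. Its group is $\Lambda_i \cong (\z/2)^{\nu - 1}$. We have $|b - i|_p < |4|_p \kappa \rho$, so the binomial series provide a trivialization of~$Z_i$ over the region $|x - i| \ge \kappa \rho$.

\subsection{The group~$Q$}

\begin{prop} \label{prop-tower}
For large~$\nu$, there are a pro-$2$ group~$Q$ with~$d(Q) \ge 3$ and $r(Q) < d(Q)^2/4$, and a surjection
\[ \chi \colon \pi_1(\p_\oo \smallsetminus B) \longrightarrow Q \, , \]
such that the $G$-cover~$f \colon C \to \p_\q$ given by any finite quotient~$G$ of~$Q$ has the following properties.
\begin{enumerate}
\item $C$ is geometrically connected.
\item All the points over~$0$ and~$\infty$ are rational.
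\item Let~$p \in W$. Over~$\q_p$, the cover~$f$ splits over~$V$. Its restriction to~$\Delta_i$ is a disjoint union of copies of the restriction of a quotient of~$Z_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Let~$F$ be the geometric pro-$2$ fundamental group of~$\p \smallsetminus B$, based at~$\infty$. It is free, with a basis $x_1, \ldots, x_{9\nu - 1}$. The group~$\pi_1(\Spec \oo)$ acts on it, by \S\ref{subsec-sga}. The action on the Frattini quotient~$F/\Phi(F)$ is trivial, since the dual of this quotient is spanned by the Kummer classes of the functions~$(x - b)/(x - b')$. By Burnside's basis theorem, used in the same way in \cite[\S 2.5]{guillot}, the action factors through the maximal pro-$2$ quotient~$\Gamma$ of~$\pi_1(\Spec \oo)$. This group has generators $g_1, \ldots, g_\delta$, where
\[ \delta = \dim_{\mathbb{F}_2} \oo^\times / \oo^{\times 2} = |S_0| + 1 = o(\nu) \, . \]
Thus $\pi_1(\p_\oo \smallsetminus B)$ maps onto the pro-$2$ group~$F \rtimes \Gamma$. The point~$\infty$ gives the obvious section of~$\Gamma$. The point~$0$ gives another, say $g_j \mapsto w_j g_j$ with~$w_j \in F$.

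Let~$\Lambda$ be the free pro-$2$ product of $\Lambda_1, \ldots, \Lambda_9$. Fix~$p \in W$, and let~$G$ be a finite quotient of~$\Lambda$. Take the trivial $G$-cover of~$V$, and over~$\Delta_i$ take the $G$-cover induced from~$Z_i$ along~$\Lambda_i \to G$. Glue them over the annuli~$V \cap \Delta_i$ using the trivializations above. By GAGA we obtain a $G$-cover of~$\p_{\q_p}$, étale outside~$B$, with a marked rational point over~$\infty$. These covers are compatible as~$G$ varies, so they define a homomorphism
\[ \lambda_p \colon F \longrightarrow \Lambda \, . \]
For $G = \Lambda / \Phi(\Lambda) = \prod \Lambda_i$, the cover is the fibre product of the~$Z_i$, which is geometrically connected. Hence~$\lambda_p$ is onto.

The group~$\Lambda$ has a minimal presentation with~$9(\nu - 1)$ generators and~$9 \binom{\nu}{2}$ relations. We can find a basis of~$F$ consisting of lifts of these generators and of~$8$ elements of~$\ker \lambda_p$. So~$\ker \lambda_p$ is normally generated by those~$8$ elements and by~$9 \binom{\nu}{2}$ elements of~$\Phi(F)$.

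Define~$Q$ as the quotient of~$F$ by the closed normal subgroup generated by
\[ g_j(x_l) x_l^{-1} \, , \qquad w_j \, , \qquad \ker \lambda_p \quad (p \in W) \, , \]
for all~$j$ and~$l$. The elements of the first kind lie in~$\Phi(F)$. Therefore
\[ d(Q) \ge 9\nu - 1 - \delta - 32 \, , \qquad r(Q) \le 9\nu\delta + \delta + 32 + 36 \binom{\nu}{2} \, . \]
So $d(Q)^2/4 \ge (81/4 + o(1)) \nu^2$, while $r(Q) \le (18 + o(1)) \nu^2$. The required inequalities hold for large~$\nu$.

The map~$F \to Q$ is invariant under each~$g_j$, so it extends to a homomorphism $F \rtimes \Gamma \to Q$ killing~$\Gamma$. This defines~$\chi$. It is onto on~$F$, and it kills both sections, which gives (1) and (2). Finally~$F \to G$ factors through~$\lambda_p$. So over~$\overline{\q}_p$, the pointed $G$-cover~$C$ is isomorphic to one of the glued covers. The isomorphism is unique, hence defined over~$\q_p$, and (3) follows.
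\end{proof}

From now on~$\nu$, $B$, $S_0$ and~$Q$ are fixed.

\section{The Hurwitz covers} \label{sec-hurwitz}

\subsection{Definition}

Put $B' = B \cup \{ 0 \}$ and $\uu = \mathbb{A}^1_\oo \smallsetminus B'$. Let~$G$ be a finite quotient of~$Q$, with cover~$f \colon C \to \p$. By Abhyankar's lemma, the normalization~$\mathcal{C}$ of~$\p_\oo$ in~$C$ is smooth over~$\oo$. Its fibres are geometrically connected, since the generic one is.

Choose points~$P$ over~$\infty$ and~$P'$ over~$0$. As~$x$ runs through~$\uu$, the sets
\[ D_x = f^{-1}(x) \cup \{ P, P' \} \]
form a divisor in~$\mathcal{C} \times_\oo \uu$ which is finite étale of degree~$n = |G| + 2$ over~$\uu$. Let~$h$ be the projection from its complement to~$\uu$. Since~$W \subset S_0$, the sheaf~$R^1h_*T$ is a finite étale cover of~$\uu$.

In its geometric generic fibre, consider the connected $T$-covers with ramification index~$2$ over every point of~$D_x$. They form a subset which is stable under~$\pi_1(\uu)$. So they define a finite étale cover
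\[ \yy(G, P, P') \longrightarrow \uu \, . \]
Its fibre over~$t \in \uu(\C)$ is~$\Omega(C(\C), D_t)$. The group~$\pi_1(\uu(\C), t)$ acts on this fibre through the mapping classes obtained by moving~$D_x$. The degree~$m$ depends only on~$G$.

\subsection{Monodromy}

\begin{prop} \label{prop-monodromy}
Suppose that~$|G|$ is large, and fix~$P$.
\begin{enumerate}
\item For each~$P'$, the monodromy group of~$\yy(G, P, P')$ over~$\C$ contains~$A_m$.
\item The~$|G|$ choices of~$P'$ give actions of~$\pi_1(\uu(\C), t)$ with distinct kernels.
\end{enumerate}
\end{prop}

\begin{proof}
We work with complex points, and write~$\Sigma = C(\C)$.

(1) Let~$X = \p \smallsetminus B'$ and~$\Sigma' = f^{-1}(X)$. Consider the space
\[ \mathcal{Z} = \{ (x, y) \in X \times \Sigma' : f(y) \ne x \} \, . \]
The sets $\Omega(\Sigma, f^{-1}(x) \cup \{ y, P' \})$ form a covering of~$\mathcal{Z}$. Both projections from~$\mathcal{Z}$ are fibre bundles. The fibre over~$y = P$ is~$\uu(\C)$, where we recover our cover. The fibre over~$x = t$ is $\Sigma' \smallsetminus f^{-1}(t)$, and its loops act by pushing the point~$P$.

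Take a loop in this last fibre which is null-homotopic in~$\Sigma'$. It lies in the kernel of $\pi_1(\mathcal{Z}) \to \pi_1(\Sigma')$, so it is homotopic in~$\mathcal{Z}$ to a loop in~$\uu(\C)$. Now the map
\[ \pi_1(\Sigma' \smallsetminus f^{-1}(t), P) \longrightarrow \pi_1(\Sigma \smallsetminus (f^{-1}(t) \cup \{ P' \}), P) \]
is onto. Let~$N$ be the normal subgroup of the target generated by the small loops around the points of~$f^{-1}(t)$. We have just seen that the monodromy group contains the permutations obtained by pushing~$P$ along the elements of~$N$.

These mapping classes form a normal subgroup of the pure mapping class group, which is itself normal in~$\mm$. They include a full twist of~$P$ with another point, and this acts non-trivially by Proposition~\ref{prop-full}(2). A non-trivial normal subgroup of~$A_m$ or~$S_m$ contains~$A_m$. Using this twice with Proposition~\ref{prop-full}(1), we obtain the claim.

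(2) Join~$P$ to~$P'$ by a path in~$f^{-1}(\p \smallsetminus B)$, and project it to~$\p \smallsetminus B$. The result is homotopic to a simple arc from~$\infty$ to~$0$, which we may take to pass through~$t$. Thicken the arc to a disc~$\Delta \subset \p \smallsetminus B$. Then~$P$ and~$P'$ lie on the same sheet over~$\Delta$. Let~$\alpha$ and~$\beta$ be the loops in~$\Delta$ which follow the arc from~$t$ and turn once around~$\infty$ and~$0$ respectively.

On a sheet whose only marked point is the moving one, these loops induce the trivial braid. So they act on the fibre of~$\yy(G, P, P')$ as the braids~$\sigma_1^2$ and~$\sigma_2^2$ of Proposition~\ref{prop-full}(2), and~$[\alpha, \beta]$ acts non-trivially. Any other point~$P''$ over~$0$ lies on a different sheet. On the fibre of~$\yy(G, P, P'')$ the two loops therefore act by braids with disjoint supports, and~$[\alpha, \beta]$ acts trivially.
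\end{proof}

\subsection{Splitting over $p$-adic discs}

The point of the next statement is that the loss in the radius does not depend on~$G$.

\begin{prop} \label{prop-split}
Let~$p$ be a prime. Suppose that the disc $|x - t| \le R$ over~$\C_p$ is disjoint from~$B'$, and that~$f$ splits over it. Then~$\yy(G, P, P')$ splits over the disc
\[ |x - t| \le r \, , \qquad \textnormal{where} \quad r = \kappa_p \, |p^2 e|_p \, R \, . \]
\end{prop}

\begin{proof}
Let~$\theta$ be a point of the fibre over~$t$, that is, a $T$-cover of~$C$ branched over~$D_t$. Each sheet over the given disc has the coordinate~$z = x - t$, and~$\theta$ is étale over $0 < |z| \le R$. By Theorem~\ref{thm-kummer}, it is Kummer over the circle~$|z| = \kappa R$.

We deform~$\theta$ with a parameter~$s$, where~$|s| \le r$. On each sheet, over the disc $|z| \le \kappa R$, take the pull-back of~$\theta$ along $z \mapsto z - s$. Over the complement in~$C$ of all the open discs $|z| < \kappa R$, take the constant family~$\theta$. Over one of the circles, the two families are induced from $w^e = z - s$ and from~$w^e = z$, along the same homomorphism. The binomial series~$(1 - s/z)^{1/e}$ converges there, because $|s/z| \le |p^2 e|$. It identifies the two families, and this identification is the identity at~$s = 0$.

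Gluing and using GAGA, we get a family of $T$-covers of~$C$ over the affinoid algebra of the disc~$|s| \le r$. It is étale outside~$D_{t+s}$, and equals~$\theta$ at~$s = 0$. So it defines a section of~$R^1h_*T$ over the disc, passing through~$\theta$. As the disc is connected, the section lies in~$\yy(G, P, P')$. Thus every point of the fibre extends to a section.
\end{proof}

\section{Specializing} \label{sec-spec}

\subsection{The integer~$t$}

For each~$p \in S_0$, choose $R_p \le |p|_p^4$ so small that the disc $|x + 1|_p \le R_p$ misses~$B'$. Every cover~$f$ in the tower splits over this disc, over~$\C_p$. For~$p \in W$ this is because the disc misses the~$\Delta_i$, and so lies in~$V$. For the other primes, which are odd, every unit on the disc is a square. So the disc has no connected étale double cover, and hence no non-trivial torsor under a $2$-group. Put
\[ r_p = \kappa_p \, |p^2 e|_p \, R_p \, . \]

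\begin{lem}
There is an integer~$t$, with $|t + 1|_p \le R_p$ for all~$p \in S_0$, which satisfies conditions (1) and (2) of Proposition~\ref{prop-hilbert}.
\end{lem}

\begin{proof}
Consider the integers $t = -1 + j \prod R_p^{-1}$ with $J < j \le 2J$. They all satisfy (2) when~$J$ is large. For~$b \in B'$ and a prime~$q > M\nu$, at most~$J/q^2 + 1$ of them have $q^2 \mid t - b$. Only primes $q = O(\sqrt J)$ can occur. So the number of integers failing (1) is at most
\[ (9\nu + 1) \, \frac{J}{M\nu} + O(\sqrt J) \, . \]
This is less than~$J$ for large~$J$, because~$M > 10$.
\end{proof}

Fix such a~$t$. Let~$S$ consist of~$S_0$ and the primes dividing~$\prod_{b \in B'} (t - b)$. Write~$\Omega(G, P, P')$ for the geometric fibre of~$\yy(G, P, P')$ over~$t$. Since~$t$ is a point of~$\uu$ over~$\z[1/S]$, the action of~$\gal$ on this set is unramified at the primes outside~$S$. We turn to the primes in~$S$.

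\subsection{The wild primes}

\begin{prop} \label{prop-wild}
For~$p \in W$, there is a finite extension~$E_p/\q_p$ over which all the points of all the sets~$\Omega(G, P, P')$ are rational.
\end{prop}

\begin{proof}
Cut~$\p$ along the nine circles $|x - i| = \rho$, obtaining the affinoids
\[ \Delta_i^\circ = \{ |x - i| \le \rho \} \, , \qquad V^\circ = \{ |x - i| \ge \rho ~\textnormal{for all}~ i \} \, . \]
By Proposition~\ref{prop-tower}(3), the curve~$C$ is glued over~$\q_p$ from pieces of two kinds. A piece is either a copy of~$V^\circ$, or the part over~$\Delta_i^\circ$ of a quotient~$Z$ of~$Z_i$. The pieces meet along circles, which~$f$ maps isomorphically to the circles in~$\p$.

Let~$\theta \in \Omega(G, P, P')$, viewed as a $T$-cover of~$C$ over~$\C_p$. Each of our circles is the middle of a copy of an annulus~$V \cap \Delta_i$. These annuli contain none of~$0$, $\infty$, $t$, so~$\theta$ is étale over them. By Theorem~\ref{thm-kummer}, $\theta$ is Kummer over every circle, in the coordinate~$z = x - i$.

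Each piece is the complement of finitely many open discs in~$\p$ or in~$Z$. Extend the restriction of~$\theta$ over these discs, using the covers induced from~$w^e = z$. By GAGA, we find that the restriction of~$\theta$ to the piece is also the restriction of one of the following:
\begin{itemize}
\item a $T$-cover of~$\p$, étale outside $\{ 0, 1, \ldots, 9, t, \infty \}$;
\item a $T$-cover of a quotient of some~$Z_i$, étale outside the points over~$\infty$.
\end{itemize}
The fundamental groups involved are finitely generated, so this is a finite list of covers. It does not depend on~$G$, $P$, $P'$ or~$\theta$.

Choose models for all these covers over a finite extension~$E_p$ of~$\q_p$. Pick a $\q_p$-point on each of the nine circles, and enlarge~$E_p$ so that the fibres of the models over these points are rational. Then any isomorphism over~$\C_p$ between the restrictions of two models to circles is defined over~$E_p$. Indeed, it is a geometric component of a finite étale cover of the circle, namely the cover parametrizing isomorphisms, and this component contains an $E_p$-rational point.

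So~$\theta$ is glued from covers defined over~$E_p$, by isomorphisms defined over~$E_p$. By GAGA it has an algebraic model over~$E_p$.
\end{proof}

\subsection{The tame primes}

Let~$p \in S \smallsetminus W$, and apply Lemma~\ref{lem-twists} to $\Xi = B \cup \{ 0, \infty, t \}$. As~$p$ is odd, $\chi$ induces a homomorphism $\chi_p \colon \tilde\pi \to Q$. The group~$\chi_p(s(I_p))$ is a pro-$2$ quotient of~$I_p$, so it is procyclic. List a generator of it, together with the elements~$\chi_p(\gamma_i)$.

Do this for all~$p \in S \smallsetminus W$. By Lemma~\ref{lem-gs}, there are a power~$k$ of~$2$ and an infinite quotient~$Q'$ of~$Q$ in which the $k$-th powers of all the listed elements are trivial.

\begin{prop} \label{prop-tame}
Let~$G$ be a finite quotient of~$Q'$, and~$p \in S \smallsetminus W$. Then~$I_p(ke)$ acts trivially on~$\Omega(G, P, P')$.
\end{prop}

\begin{proof}
Let~$\tilde N$ be the kernel of~$\tilde\pi \to G$, and~$N = \tilde N \cap \pi$. The orders of~$G$ and~$T$ are prime to~$p$. So a point of~$\Omega(G, P, P')$ is determined by the conjugacy class of a homomorphism $\theta \colon N \to T$. An element of~$I_p$ acts through conjugation by any of its lifts in~$\tilde N$.

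All the conjugates of~$\gamma_i^k$ in~$\pi$ lie in~$N$. Hence~$\theta$ kills all the conjugates of~$\gamma_i^{ke}$. If~$\sigma \in I_p(ke)$, then~$s(\sigma)$ lies in~$\tilde N$ by the choice of~$Q'$. It acts trivially on~$\pi$ modulo those conjugates, by Lemma~\ref{lem-twists}. So it fixes~$\theta$.
\end{proof}

For these primes we put $E_p = \q_p(p^{1/ke})$.

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm-q}]
Let~$G$ be a finite quotient of~$Q'$ of large order, and fix~$P$. Let~$\yy$ be the disjoint union of the covers~$\yy(G, P, P')$, for all~$P'$. For~$p \in S_0$, the disc $|x + 1|_p \le R_p$ is also the disc $|x - t|_p \le R_p$. So~$\yy$ splits over $|x - t|_p \le r_p$, by Proposition~\ref{prop-split}.

By Proposition~\ref{prop-hilbert}, the groups~$\gal$ and~$\pi_1(\uu)$ induce the same permutations of the fibre of~$\yy$ over~$t$. These include the permutations induced by~$\pi_1(\uu(\C), t)$. Proposition~\ref{prop-monodromy} now shows that each~$\Omega(G, P, P')$ corresponds to a full field~$L$ of degree~$m$, and that the~$|G|$ fields obtained have distinct Galois closures. They are unramified outside~$S$, and they satisfy (3) by Propositions~\ref{prop-wild} and~\ref{prop-tame}.

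The genus~$g$ of~$C$ satisfies $2g \le 9\nu |G|$, by the Riemann--Hurwitz formula. So Proposition~\ref{prop-full} gives $\log m = O(|G|)$, and also~$m \to \infty$ as~$|G| \to \infty$. Since~$Q'$ is infinite, $|G|$ can be arbitrarily large. The bound on the root discriminants is obtained in the next proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Krasner's lemma there is a Galois number field~$K$ whose completions above each~$p \in S$ contain~$E_p$. We may assume that~$K$ contains~$\sqrt{-1}$, and~$\sqrt p$ for all~$p \in S$.

Let~$L$ be one of the fields just constructed. Then~$\tilde L K / K$ is unramified at the finite places by (2) and (3), and at the infinite ones because~$K$ is totally complex. In particular the root discriminants of~$L$ and~$\tilde L$ are at most that of~$K$.

The field~$\tilde L \cap K$ is Galois over~$\q$, and it contains the quadratic subfield of~$\tilde L$ if there is one. For large~$m$ it is not all of~$\tilde L$. Therefore $\Gal(\tilde L K / K) \cong A_m$.

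Finally, two distinct closures~$\tilde L_1$ and~$\tilde L_2$ with the same~$m$ meet in a field of degree at most~$2$. Their compositum has degree at least~$(m!)^2/8$, which exceeds $[K : \q] \, m!$ for large~$m$. So $\tilde L_1 K \ne \tilde L_2 K$, and we have at least~$\varepsilon \log m$ distinct extensions.
\end{proof}

\section{Concluding comments}

All our covers are branched over the fixed set $B \cup \{ 0, \infty, t \}$ of rational points of the line. After composition with one Belyi map defined over~$\q$, they become $M_{11}$-dessins in the sense of~\cite{guillot}. So we have found explicit families of these on which~$\gal$ acts through a full alternating or symmetric group. This does not decide whether the alternating factors of~$\mathcal{GT}_{\!1}(M_{11})$ itself are reached.

Several problems remain. The first is the size of~$K$. We have not estimated its degree or its root discriminant, which are certainly enormous. The fields~$E_p$ for~$p \in W$ must accommodate all the covers listed in Proposition~\ref{prop-wild}, and we see no way to make them small. So the case of a quadratic base field is still open. The same goes for a totally real base field, as we have no control over complex conjugation.

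Next, our degrees~$m$ count covers, and form a very sparse set. Is there a number field with an unramified $A_m$-extension for every large~$m$?

Finally, the conjecture of Roberts and Venkatesh asks for infinitely many full fields unramified outside any set containing the primes which divide the order of a non-abelian simple group. Our set~$S$ is much larger than~$W$, and we do not prove that conjecture. The primes dividing the numbers~$t - b$ are what allows~$t$ to be large in Proposition~\ref{prop-hilbert}, so a set such as~$\{ 2, 3, 5 \}$ seems to call for another idea.

\end{document}
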